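# Entire solutions of the phase-separation system modelled on arbitrary harmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every nonconstant harmonic function $h$ on $\mathbb R^N$, with no symmetry or growth assumption, we construct a positive entire solution of $\Delta u=uv^2$, $\Delta v=u^2v$ asymptotic to $(h^+,h^-)$. Conversely, every positive entire solution is asymptotic to such a pair. The error is essentially the square root of the size of $h$, and the exponent $1/2$ is optimal.

## 1. Introduction

Let $N\ge2$. We consider nonnegative classical solutions of
$$\varepsilon^4\Delta u=uv^2,\qquad \varepsilon^4\Delta v=u^2v, \tag{$S_\varepsilon$}$$
and always write $w=u-v$. Theorems 1–3 concern entire solutions of $(S_1)$.

### Previous results

- Berestycki, Lin, Wei and Zhao [BLWZ] found the one-dimensional solution. It is unique up to the obvious invariances [BTWW], and Wang [W1, W2] proved that every positive solution of linear growth is one-dimensional.
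- Berestycki, Terracini, Wang and Wei [BTWW] constructed planar solutions modelled on $\operatorname{Re}z^d$. They also showed that normalized blow-downs of solutions of polynomial growth converge, along subsequences, to the positive and negative parts of homogeneous harmonic polynomials.
- Soave and Zilio [SZ1] constructed solutions of exponential growth, modelled on $\cosh x\sin y$ and $e^x\sin y$. In [SZ2] they constructed equivariant solutions of polynomial growth in every dimension, with the least growth that the symmetry group allows.
- For bounded solutions of $(S_\varepsilon)$, the local bound $uv\le C\varepsilon^2$ is proved in [SZ3].

As far as I know, these are the strongest existence results for positive entire solutions. All of them use a symmetry exchanging $u$ and $v$, and none gives faster than exponential growth.

### New results

We work in two settings.

- In the *Euclidean setting*, $|x|_*=|x|$.
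- In the *periodic setting*, $x=(x_1,y)$ and $|x|_*=|x_1|$. Functions on $\mathbb R^N$ or on slabs are periodic in $y$ with respect to a lattice of full rank in $\mathbb R^{N-1}$. The *frequencies* are the $\xi$ for which $e^{i\xi\cdot y}$ is periodic.

Put $\Omega_r=\{|x|_*<r\}$. For a solution $(u,v)$ and a harmonic function $h$, let
$$M_h(r)=\sup_{\Omega_r}|h|,\qquad \mathcal E(r)=\sup_{\Omega_r}\big(|u-h^+|+|v-h^-|\big).$$
Theorems 1 and 2 are in the Euclidean setting. We say that $(u,v)$ is *modelled on* $h$ if
$$\mathcal E(r)\le M_h(r)^{1/2+o(1)}$$
as $r\to\infty$ outside a set $F$ with $\int_F dr/r<\infty$. By monotonicity, this implies $\mathcal E(r)\le M_h(\kappa r)^{1/2+o(1)}$ for every $\kappa>1$, with no exceptional set.

**Theorem 1.**

(a) For every nonconstant harmonic function $h$ on $\mathbb R^N$ there is a positive entire solution modelled on $h$.

(b) Every positive entire solution is modelled on some nonconstant harmonic function.

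In particular, there are solutions of arbitrarily fast growth.

For polynomial and exponential growth we prove more. Let $\mathcal S_d$ be the set of positive entire solutions for which $d$ is the least positive integer with $u+v=O(|x|^d)$ at infinity.

**Theorem 2.** There is a surjective map $(u,v)\mapsto h$ from $\mathcal S_d$ onto the set of all harmonic polynomials of degree $d$, homogeneous or not, such that for large $r$
$$c\,r^{(d-1)/2}\le\mathcal E(r)\le C\,r^{(d-1)/2}.$$
If $d$ is odd, the upper bound carries an extra factor $\log r$. The constants $c,C>0$ depend on the solution.

Thus $r^{-d}(u,v)(r\,\cdot)$ converges without passing to subsequences, and every homogeneous harmonic polynomial of degree $d$ occurs as a blow-down. The proof of the lower bound applies to every solution modelled on $h$. Hence the exponent $1/2$ in Theorem 1 cannot be lowered.

**Theorem 3** (periodic setting). Let $h$ be harmonic with finitely many Fourier modes in $y$, and suppose that the largest $|\xi|$ occurring in $h$ is $\alpha>0$. Then there is a positive periodic solution such that for large $r$
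$$c\,e^{\alpha r/2}\le\mathcal E(r)\le C\,e^{\alpha r/2}.$$
If $\alpha/2$ is the length of a frequency, the upper bound carries an extra factor $r$. Conversely, for any $\alpha>0$, every periodic solution with $u+v=O(e^{\alpha|x_1|})$ satisfies this upper bound for some periodic harmonic $h$.

For $h=\cosh x\sin y$, the case of the main theorem of [SZ1], we obtain $(u,v)=(h^+,h^-)+O(e^{|x|/2})$ pointwise, and this rate is exact.

**Corollary.** For $N=2$ and every $d\ge2$, there is a solution in $\mathcal S_d$ whose interface $\{u=v\}$ consists of exactly $d$ disjoint smooth unbounded curves.

Open Problem 4 of [BTWW] asks for interfaces with several disjoint curves. The solutions of [SZ1] have infinitely many. The corollary gives every finite number.

Everything rests on a local estimate, which needs no flatness, minimality or frequency bound. Let
$$D(w;G)=\inf\Big\{\sup_G|w-\phi|:\ \phi\text{ harmonic in }G\Big\}.$$

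**Theorem 4.** Let $(u,v)$ solve $(S_\varepsilon)$ in $B_{4r}(x_0)$, and let $\omega$ be the oscillation of $w$ there. Then, with $C=C(N)$,
$$D(w;B_r(x_0))\le C\varepsilon\sqrt{\omega/r},\qquad \min(u,v)(x_0)\le C\varepsilon\sqrt{\omega/r}+C\varepsilon^2/r.$$

I do not claim that $h$ determines the solution uniquely.

The proofs borrow several familiar ideas: approximate solutions built from the one-dimensional profile (compare [KPV]), the sliding method, linearization by compactness in the manner of Savin and De Silva, the half-relaxed limits of Barles and Perthame, Mittag-Leffler summation, and Borel's growth lemma.

## 2. Tools

We use three published results.

**(F1)** [BLWZ] For $N=1$, $(S_1)$ has a positive solution $(U,V)$ of linear growth with $V(t)=U(-t)$ and $U'>0$.

**(F2)** [NTTV, TT, DWZ; interior version in W1] If $\varepsilon_k\to0$, uniformly bounded solutions of $(S_{\varepsilon_k})$ in a ball have a subsequence converging locally uniformly to $(\phi^+,\phi^-)$, with $\phi$ harmonic.

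**(F3)** No positive entire solution is $O(|x|^\theta)$ with $\theta<1$ [NTTV]. A positive entire solution of linear growth is $(U,V)(x_1)$ up to rigid motions and scaling [W2, BTWW].

Scale $(U,V)$ so that $U'(+\infty)=1$. Then $0<U'<1$ by convexity. Since $U''=V^2U$ and $V(-\infty)=\infty$, comparison gives $U(t)\le Ce^{2t}$ for $t\le0$. Hence
$$UV+U''\le Ce^{-|t|},\qquad |U-t^+|+|U-tU'|\le C. \tag{2.1}$$

*Scaling.* If $(u,v)$ solves $(S_\varepsilon)$, then $A^{-1}(u,v)(x_0+r\,\cdot)$ solves $(S_{\varepsilon/\sqrt{rA}})$.

We also use
$$\varepsilon^4\Delta w=-uvw,\qquad \min(u,v)\le|u-h^+|+|v-h^-|\le|w-h|+2\min(u,v). \tag{2.2}$$

The next lemma is a form of the Keller–Osserman bound.

**Lemma 1.** Let $f\in C^2(B_\rho(x_0))$ be bounded above, let $\sigma\ge0$, and suppose that $\varepsilon^4\Delta f\ge f^3/4+\sigma$ on $\{f\ge0\}$. Put $a=4\sqrt{2N+8}\,\varepsilon^2/\rho$. Then $f(x_0)\le a$. If $\sigma>a^3$, then $f(x_0)<0$.

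*Proof.* The function $Z=a(1-|x-x_0|^2/\rho^2)^{-1}$ satisfies $\varepsilon^4\Delta Z\le Z^3/16$. Consider a maximum point of $f-Z$.

If $f(x_0)>a$, then at that point $f>Z$ and $f^3/4\le Z^3/16$, which is impossible. If $f(x_0)\ge0$, then at that point $f\ge Z-a\ge0$, so
$$\tfrac14(Z-a)^3+\sigma\le\tfrac1{16}Z^3\le\tfrac14(Z-a)^3+\tfrac14a^3.$$
This forces $\sigma\le a^3$. ∎

If $w\le b$ with $b\ge0$, then $f=u-b$ satisfies $u,v\ge f$. Lemma 1 therefore gives
$$u(x_0)\le\sup_{B_\rho(x_0)}w^++C\varepsilon^2/\rho,\qquad v(x_0)\le\sup_{B_\rho(x_0)}w^-+C\varepsilon^2/\rho. \tag{2.3}$$
Comparison with $\sum_i\cosh(Kx_i)$ shows that
$$0\le f\le b,\quad \Delta f\ge K^2f\ \text{ in }B_\rho\quad\Longrightarrow\quad f(0)\le2Nb\,e^{-K\rho/\sqrt N}. \tag{2.4}$$

Let $\tilde w$ be the convolution of $w$ with a radial mollifier at scale $\rho$, supported in $B_\rho$. This operation fixes harmonic functions, so
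$$|w-\tilde w|(x)+\rho^2|\Delta\tilde w|(x)\le C\,D(w;B_\rho(x)). \tag{2.5}$$
Compare $\tilde w$ with its harmonic replacement in $\Omega_r$, using the barrier $r^2-|x|_*^2$. For $\rho\le r$ this gives
$$D(w;\Omega_r)\le C(r/\rho)^2\sup_{x\in\overline\Omega_r}D(w;B_\rho(x)). \tag{2.6}$$

## 3. Barriers

**Lemma 2.** Given $B\ge1$, there are positive constants $K,Q,C_1,\varepsilon_0$, depending only on $N$ and $B$, with the following property. Let $\varepsilon<\varepsilon_0$, and let $\Phi$ be smooth and satisfy, on the closure of an open set,
$$\|\Phi\|_{C^4}\le B,\qquad|\nabla\Phi|\ge1/B,\qquad\Delta\Phi\le-Q\varepsilon. \tag{3.1}$$
Put $\eta=K\varepsilon^3$ and $c_\varepsilon=C_1\varepsilon|\log\varepsilon|$. Then there are smooth functions $\bar u>0$ and $\underline v>-\eta$ on that set such that
$$\varepsilon^4\Delta\bar u\le\bar u(\underline v^+)^2-\varepsilon^5,\qquad \varepsilon^4\Delta\underline v\ge\bar u^2\underline v+\varepsilon^5, \tag{3.2}$$
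$$|\bar u-\Phi^+|+|\underline v-\Phi^-|\le C_1\varepsilon,\qquad \bar u>(\Phi-c_\varepsilon)^+,\qquad \underline v<(\Phi-c_\varepsilon)^-. \tag{3.3}$$
They vary continuously when a constant is added to $\Phi$.

*Proof.* Define
$$\mu_0=|\nabla\Phi|^{1/2},\qquad b=-\frac{\nabla\Phi\cdot\nabla\log\mu_0}{3\mu_0^4},\qquad \mu=\mu_0e^{b\Phi},\qquad\lambda=\varepsilon\mu,\qquad t=\Phi/\lambda.$$
Both $\mu$ and $1/\mu$ are bounded in $C^2$. We have
$$|\nabla\Phi-\Phi\nabla\log\mu|^2=\mu_0^4-2\Phi\,(\nabla\Phi\cdot\nabla\log\mu_0+b\mu_0^4)+O(\Phi^2),$$
$$\mu^4=\mu_0^4(1+4b\Phi)+O(\Phi^2).$$
By the choice of $b$, these agree up to $O(\Phi^2)$. Since $\lambda\nabla t=\nabla\Phi-\Phi\nabla\log\mu$, it follows that
$$\lambda|\nabla t|^2=\varepsilon^{-4}\lambda^3+O(\varepsilon t^2).$$

Let $p=\lambda U(t)$ and $q=\lambda V(t)$. Differentiation gives
$$\Delta p=\lambda|\nabla t|^2U''+U'\Delta\Phi+(U-tU')\Delta\lambda,$$
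and likewise for $q$. By (2.1),
$$\Delta p=\varepsilon^{-4}pq^2+U'(t)\Delta\Phi+O(\varepsilon),\qquad \Delta q=\varepsilon^{-4}p^2q-U'(-t)\Delta\Phi+O(\varepsilon).$$

Set $\bar u=p+\eta$, $\underline v=q-\eta$ and $F=V^2-2UV-1$. For fixed $K$ and small $\varepsilon$ we have $2\eta q\le\lambda^2$. Therefore
$$\bar u(\underline v^+)^2\ge(p+\eta)(q^2-2\eta q)\ge pq^2+\eta\lambda^2F(t),$$
$$\bar u^2\underline v\le p^2q+\eta(2pq+\eta q-p^2)\le p^2q-\eta\lambda^2F(-t).$$
So (3.2) holds provided that
$$QU'(s)+K\mu^2F(s)\ge C_2\quad\text{for all }s\in\mathbb R,$$
for a certain $C_2=C_2(N,B)$. The function $F$ is bounded below, and $F\ge1$ on some half-line $s\le s_0$. Choose $K$ so that the inequality holds there. Then choose $Q$ so that it holds for $s\ge s_0$, where $U'(s)\ge U'(s_0)>0$.

The first two claims in (3.3) follow from (2.1) and $\bar u>0$. For the third, $-1<V'<0$ gives
$$q\le(\Phi-c_\varepsilon)^-+\lambda V(c_\varepsilon/\lambda).$$
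If $C_1\ge2\sup\mu$, the last term is at most $C\varepsilon^5<\eta$. ∎

These barriers give a comparison principle for $w$ alone. No ordering of the separate components on the boundary is required.

**Lemma 3.** Given $B\ge1$ and $\rho>0$, there are $Q,C,\varepsilon_0$ with the following property. Let $\varepsilon<\varepsilon_0$, let $\Phi$ satisfy (3.1) on $\overline B_{2\rho}$, and let $(u,v)$ solve $(S_\varepsilon)$ near $\overline B_{2\rho}$ with $u,v\le1$. Then
$$\max_{\overline B_{2\rho}}(w-\Phi)\le\max_{\overline B_{2\rho}\setminus B_\rho}(w-\Phi)+C\varepsilon.$$

*Proof.* Apply Lemma 2, with constant $2B+2$, to $\Phi+c$ for $|c|\le B+2$. By continuity, $c$ can be chosen so that $w-(\bar u-\underline v)$ has maximum $0$ on $\overline B_{2\rho}$. Let $x_0$ be a maximum point. If $x_0\notin B_\rho$, the claim follows from (3.3).

Suppose $x_0\in B_\rho$. Put $f_1=u-\bar u$ and $f_2=\underline v-v$. Then $f_1+f_2\le0$ in $B_\rho(x_0)$, with equality at $x_0$.

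Where $f_1\ge0$ we have $v\ge\underline v+f_1$. Thus $v\ge\underline v^+$ and $v\ge(f_1-\eta)^+$, so
$$\varepsilon^4\Delta f_1\ge f_1v^2+\varepsilon^5\ge\big((f_1-\eta)^+\big)^3+\varepsilon^5\ge\tfrac14f_1^3-\eta^3+\varepsilon^5.$$
Where $f_2\ge0$ we have $\bar u\ge u+f_2$, so
$$\varepsilon^4\Delta f_2\ge\bar u^2f_2+\varepsilon^5\ge f_2^3+\varepsilon^5.$$
Apply Lemma 1 with $\sigma=\varepsilon^5/2$. For small $\varepsilon$ this exceeds $a^3=C\varepsilon^6/\rho^3$. We get $f_1(x_0)<0$ and $f_2(x_0)<0$, a contradiction. ∎

## 4. The interior estimate

**Proposition 4.** If $(u,v)$ solves $(S_\varepsilon)$ in $B_1$ and $u,v\le1$, then $D(w;B_{1/2})\le C(N)\varepsilon$.

*Proof.* Let $\Gamma(\varepsilon)$ be the supremum of $D(w;B_{1/2})/\varepsilon'$ over all $\varepsilon'\ge\varepsilon$ and all such solutions of $(S_{\varepsilon'})$. Then $\Gamma$ is nonincreasing and $\Gamma(\varepsilon)\le1/\varepsilon$.

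Suppose that $\Gamma$ is unbounded. Near-maximizers for $\Gamma(1/k)$ give solutions $(u_k,v_k)$ of $(S_{\varepsilon_k})$ with
$$\delta_k:=D(w_k;B_{1/2})\ge\tfrac12\varepsilon_k\Gamma(\varepsilon_k),\qquad\delta_k/\varepsilon_k\to\infty.$$
In particular $\varepsilon_k\to0$. If $u_k,v_k\le A\le1$ in $B_r(x)\subset B_1$, rescaling increases the parameter to $\varepsilon_k/\sqrt{rA}$. Hence
$$D(w_k;B_{r/2}(x))\le2\delta_k\sqrt{A/r}. \tag{4.1}$$

Take $A=1$ and $r=1/8$, and use (2.6). We obtain harmonic functions $\phi_k$ such that
$$z_k=(w_k-\phi_k)/\delta_k$$
is uniformly bounded in $G=B_{3/4}$. By (F2), along a subsequence $(u_k,v_k)\to(\phi^+,\phi^-)$ locally uniformly in $B_1$. Therefore $\delta_k\to0$ and $\phi_k\to\phi$ in $C^\infty_{\rm loc}(G)$.

If $\phi\equiv0$, then (4.1) holds for large $k$ with $r=1/8$, $x\in\overline B_{1/2}$ and $A$ arbitrarily small. Then (2.6) gives $\delta_k=o(\delta_k)$. So $\phi\not\equiv0$.

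Let $Z=\{\phi=0\}$ and $\Sigma=Z\cap\{\nabla\phi=0\}$. The set $Z$ has measure zero. At each point of $\Sigma$, some derivative of $\phi$ has zero gradient and nonzero Hessian. That Hessian is traceless, so it has rank at least two. Thus $\Sigma$ lies in a countable union of submanifolds of codimension two. It is therefore a closed polar set, removable for bounded harmonic functions.

We show that a subsequence of $z_k$ converges locally uniformly in $G$ to a harmonic function. This contradicts $D(z_k;B_{1/2})=1$.

*Step 1: away from $Z$.* Near a point outside $Z$, one component is bounded below. By (2.4), the other is $O(e^{-c/\varepsilon_k^2})$. By (2.2), $\Delta z_k\to0$ locally uniformly in $G\setminus Z$. So a subsequence converges locally uniformly there to a bounded harmonic function $z$.

*Step 2: on $Z\setminus\Sigma$.* Define
$$z^*(x)=\limsup_{k\to\infty,\ y\to x}z_k(y),\qquad z_*(x)=\liminf_{k\to\infty,\ y\to x}z_k(y).$$
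We claim that the upper semicontinuous function $z^*$ is subharmonic in $G\setminus\Sigma$. If not, there is a quadratic polynomial $\psi$ with $\Delta\psi<0$ such that $z^*-\psi$ has a strict local maximum at some $x_0\notin\Sigma$. By Step 1, $x_0\in Z$, so $\nabla\phi(x_0)\ne0$.

Choose $\rho$ so that the maximum is strict on $\overline B_{2\rho}(x_0)\subset G$ and $\nabla\phi\ne0$ there. Since $\delta_k/\varepsilon_k\to\infty$, Lemma 3 applies to $\Phi=\phi_k+\delta_k\psi$ for large $k$. Divide its conclusion by $\delta_k$ and let $k\to\infty$. This gives
$$(z^*-\psi)(x_0)\le\max_{\rho\le|x-x_0|\le2\rho}(z^*-\psi),$$
a contradiction.

Exchanging $u$ and $v$ shows that $z_*$ is superharmonic in $G\setminus\Sigma$. Thus $z^*-z_*$ is nonnegative and subharmonic there, and it vanishes almost everywhere. By the mean value inequality it vanishes identically.

So $z_k$ converges locally uniformly in $G\setminus\Sigma$ to a bounded harmonic function $z$. This function extends harmonically to $G$, and $z_k\to z$ in $L^1(G)$.

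*Step 3: on $\Sigma$.* Let $x_0\in\Sigma$ and fix a small $r$. For large $k$ we have $u_k,v_k\le Cr^2$ in $B_r(x_0)$, with $C$ independent of $r$. By (4.1) there are harmonic functions $\psi_k$ with
$$|z_k-z-\psi_k|\le C\sqrt r\quad\text{in }B_{r/2}(x_0).$$
The mean value property and the $L^1$ convergence give $|\psi_k|\le C\sqrt r+o(1)$ in $B_{r/4}(x_0)$. Hence $z^*(x_0)$ and $z_*(x_0)$ are within $C\sqrt r$ of $z(x_0)$.

Letting $r\to0$, we find $z^*=z_*=z$ throughout $G$. This is the required convergence. ∎

**Proof of Theorem 4.** By scaling, assume $x_0=0$ and $r=\varepsilon=1$. If $\omega\le1$, then $D(w;B_1)\le\omega\le\sqrt\omega$, and (2.3) gives $\min(u,v)(0)\le\omega+C$.

Let $1<\omega<\infty$ and put $a=\inf_{B_4}|w|$.

- If $a\le\omega$, then $u,v\le C\omega$ in $B_3$ by (2.3). Proposition 4, rescaled, gives $D(w;B_1)\le C\sqrt\omega$.
- If $a>\omega$, we may assume $a\le w\le2a$. Then $v\le C$ and $a\le u\le Ca$ in $B_3$. By (2.4), $|\Delta w|\le Ca^2e^{-ca}\le C$ in $B_2$. So $D(w;B_1)\le C$.

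This proves the first estimate. The approximating harmonic function has oscillation at most $C\omega$ in $B_1$, and hence gradient at most $C\omega$ in $B_{1/2}$. So $w$ has oscillation at most $C\sqrt\omega$ in $B_\rho$, where $\rho=1/(2\sqrt\omega)$. Applying (2.3) in $B_\rho$ to the component that is smaller at $0$ gives $\min(u,v)(0)\le C\sqrt\omega$. ∎

## 5. The Dirichlet problem

**Proposition 5.** In either setting, let $g$ be harmonic near $\overline\Omega_1$ with $\|g\|_{C^4(\overline\Omega_1)}\le1$. Let $(u,v)\in C(\overline\Omega_1)^2$ be any solution of $(S_\varepsilon)$ in $\Omega_1$ with boundary values $(g^+,g^-)$. Then
$$|w-g|\le C(N)\,\varepsilon\log(2+1/\varepsilon)\quad\text{in }\Omega_1.$$

*Proof.* By subharmonicity $u,v\le1$, so we may assume that $\varepsilon$ is small. Put
$$\varrho=1-|x|_*^2,\qquad G=\{0<\varrho<1/2\},\qquad\sigma=\varepsilon|\log\varepsilon|.$$
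Lemma 2 applies on $\overline G$ to $\Phi_c=g+6\varrho+c$, uniformly for $0\le c\le3$.

On $\partial G$ we have $u\le\Phi_0^+$ and $v\ge\Phi_0^-$. By (3.3), the inequalities $u<\bar u_c$ and $v>\underline v_c$ hold on $\partial G$ for all $c\in[c_\varepsilon,3]$. They hold on all of $\overline G$ for $c=3$.

Decrease $c$ from $3$ to $c_\varepsilon$. At a first contact we would have $u\le\bar u_c$ and $v\ge\underline v_c$, with equality in one of them at an interior point. At that point, (3.2) gives $\Delta(u-\bar u_c)>0$ or $\Delta(\underline v_c-v)>0$, respectively. This is impossible at a maximum, so the inequalities persist down to $c=c_\varepsilon$.

Apply the same argument to $(v,u,-g)$, and use $|w-g|\le2$ outside $G$. We obtain
$$|w-g|\le6\varrho+C\sigma\quad\text{in }\Omega_1. \tag{5.1}$$

Let $\varrho(x)>\sigma$ and $r=\varrho(x)/16$. In $B_{4r}(x)$ we have $\varrho(x)/2\le\varrho\le3\varrho(x)/2$. By (5.1), $w$ has oscillation at most $Cr$ there. By Theorem 4, $(w-g)(x)$ differs from the mean of $w-g$ over $B_r(x)$ by at most $C\varepsilon$.

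On the other hand, $\chi=\log(\varrho/\sigma)$ satisfies $\Delta\chi\le-2/\varrho^2$. So $\chi(x)$ exceeds its mean over $B_r(x)$ by at least $c(N)>0$.

For large $A=A(N)$, the maximum of $\pm(w-g)-A\varepsilon\chi$ over $\{\varrho\ge\sigma/2\}$ is therefore attained where $\varrho\le\sigma$. By (5.1),
$$|w-g|\le C\sigma+A\varepsilon\log(2/\sigma)\le C\sigma.\qquad∎$$

## 6. A correspondence between solutions and harmonic functions

In this section $0<\varepsilon\le1$, and constants do not depend on $\varepsilon$.

Fix radii $0<r_1<r_2<\cdots\to\infty$ and numbers $M_j\ge1$. Write $G_j=\Omega_{r_j}$, and let $\|\cdot\|_j$ be the supremum norm on $G_j$. Let $P_jw$ be the harmonic function in $G_j$ with boundary values $w$. Put
$$D_j=\|w-P_jw\|_j,\qquad\tau_j=\min\Big(1,\frac{r_{j+1}}{r_j}-1\Big),\qquad b_j=\tau_j^{-3}\sqrt{\frac{M_{j+1}}{r_j}}\,\log(2+r_jM_{j+1}).$$
The maximum principle gives $D_j\le2D(w;G_j)$.

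Let $X\ge1$. Suppose that $(u,v)$ is a solution in $G_{j+1}$ with $\|w\|_{j+1}\le XM_{j+1}$. Theorem 4 with radius $\tau_jr_j/4$, together with (2.6), gives
$$D_j+\|\min(u,v)\|_j\le C\varepsilon\,\tau_j^{-3}\sqrt{XM_{j+1}/r_j}\le CX^{1/2}b_j. \tag{6.1}$$

Suppose instead that $(u,v)$ is a solution in $G_j$ with boundary values $(g^+,g^-)$, where $g$ is harmonic in $G_{j+1}$ and $\|g\|_{j+1}\le XM_{j+1}$. Rescale with $r=r_j$ and $A=C\tau_j^{-4}XM_{j+1}$. Proposition 5 gives
$$D_j=\|w-g\|_j\le C\sqrt{A/r_j}\,\log(2+r_jA)\le CX^{3/4}b_j. \tag{6.2}$$
In both estimates $C=C(N,r_1)$.

Assume that for each $j$ we have a linear map $L_j$ from the bounded harmonic functions on $G_j$ into a finite-dimensional space of entire harmonic functions, and numbers $a_{ij}$ such that
$$\|L_j\phi\|_i\le a_{ij}\|\phi\|_j\quad(i>j),\qquad\|\phi-L_j\phi\|_i\le a_{ij}\|\phi\|_j\quad(i\le j). \tag{6.3}$$
Assume also that
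$$W_i:=b_i+\sum_{j\ge1}a_{ij}b_{j+1}\le CM_i\quad\text{for all }i. \tag{6.4}$$

Set $\psi_j=P_{j+1}w-P_jw$ in $G_j$. By the maximum principle, $\|\psi_j\|_j\le D_{j+1}$. Define the linear operators
$$\Theta_Jw=\sum_{j<J}L_j\psi_j,\qquad\Lambda_Jw=P_Jw-\Theta_Jw.$$
For $i\le J$, telescoping gives
$$\Lambda_Jw=P_iw-\sum_{j<i}L_j\psi_j+\sum_{i\le j<J}(\psi_j-L_j\psi_j)\quad\text{in }G_i. \tag{6.5}$$

**Proposition 6.** Assume (6.3) and (6.4).

(i) If $(u,v)$ is an entire solution with $\|w\|_j=O(M_j)$, then $\Lambda_Jw$ converges locally uniformly to an entire harmonic function $h=\Lambda w$, and
$$\mathcal E(r_i)\le D_i+2\|\min(u,v)\|_i+\sum_ja_{ij}D_{j+1}\le CW_i. \tag{6.6}$$

(ii) For every nonconstant entire harmonic $h$ with $\|h\|_j=O(M_j)$, there is a positive entire solution with $\|w\|_j\le CM_j$ and $\Lambda w=h$.

*Proof.* Part (i) follows from (6.1), (6.3), (6.5) and (2.2).

For (ii), we first fix $J$ and solve $\Lambda_Jw=h$ in $G_J$. Let $Y$ be the finite-dimensional space spanned by the ranges of $L_1,\dots,L_{J-1}$, with norm $\|\cdot\|_{J+1}$.

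Consider any solution in $G_J$ with boundary values $(g^+,g^-)$, where $g=h+p$, $p\in Y$ and $\|p\|_{J+1}\le R$. The operator $\Theta_J:C(\overline G_J)\to Y$ is bounded and vanishes on harmonic functions. So (6.2) gives
$$\|\Theta_Jw\|_{J+1}\le C_J\|w-g\|_J\le C_J(1+R)^{3/4}<R \tag{6.7}$$
once $R$ is large. Fix such an $R$, and let $\pi$ be the radial retraction of $Y$ onto its closed ball of radius $R$.

Let $\mathcal K\subset C(\overline G_J)^2\times Y$ be the closed convex set defined by
$$0\le u,v\le\|h\|_{J+1}+R,\qquad\|p\|_{J+1}\le R.$$
Map $(u,v,p)$ to $(\hat u,\hat v,\pi\Theta_J(u-v))$, where
$$\varepsilon^4\Delta\hat u=v^2\hat u,\quad\varepsilon^4\Delta\hat v=u^2\hat v\ \text{ in }G_J,\qquad(\hat u,\hat v)=\big((h+p)^+,(h+p)^-\big)\ \text{ on }\partial G_J.$$
By the maximum principle, this map is continuous and preserves $\mathcal K$. It is compact, because the boundary data range over a compact set and $\Delta\hat u,\Delta\hat v$ are uniformly bounded.

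Schauder's theorem gives a fixed point. There $(u,v)$ is a classical solution, by elliptic regularity. By (6.7) the retraction is inactive, so $p=\Theta_Jw$. Since $P_Jw=g=h+p$, we have $\Lambda_Jw=h$.

Next we bound this solution independently of $J$. Let
$$X=\max\Big\{1,\ \frac{\|w\|_1}{M_1},\dots,\frac{\|w\|_J}{M_J},\ \frac{\|g\|_{J+1}}{M_{J+1}}\Big\}.$$
By (6.1) for $j<J$ and (6.2) for $j=J$, we have $D_j\le CX^{3/4}b_j$. Hence (6.3) and (6.5) give
$$\|w-h\|_i\le CX^{3/4}W_i\quad(i\le J),\qquad\|g-h\|_{J+1}=\|\Theta_Jw\|_{J+1}\le CX^{3/4}W_{J+1}.$$
By (6.4), $X\le C+CX^{3/4}$. So $X$ is bounded independently of $J$ and $\varepsilon$.

By (2.3) and elliptic estimates, a subsequence of these solutions converges locally uniformly as $J\to\infty$. The limit is an entire solution with $\|w\|_j\le CM_j$. The terms of the sums in (6.5) are dominated by $Ca_{ij}b_{j+1}$, so the limit satisfies $\Lambda w=h$.

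Each component is either positive or identically zero. If one vanished, the other would be a nonnegative entire harmonic function, hence constant. Then $h=\Lambda w$ would be constant. So both components are positive. ∎

## 7. Polynomial and exponential growth

Let $\phi=\sum_\ell\phi_\ell$ be the homogeneous expansion of a bounded harmonic function in $B_r$. The standard bound on zonal harmonics gives
$$\sup_{B_s}|\phi_\ell|\le C(1+\ell)^{N-2}(s/r)^\ell\sup_{B_r}|\phi|\qquad(s>0). \tag{7.1}$$

### Existence and upper bounds in Theorems 2 and 3

*Polynomial case.* Take $r_j=e^j$, $M_j=e^{dj}$ and $\gamma=(d-1)/2$. Let $L_j\phi=\sum_{\ell\le\gamma}\phi_\ell$. Put $\gamma_-=\lfloor\gamma\rfloor$ and $\gamma_+=\gamma_-+1$.

*Periodic case.* Take $r_j=j$, $M_j=e^{\alpha j}$ and $\gamma=\alpha/2$. Let $L_j$ keep the Fourier modes $\phi_\xi(x_1)e^{i\xi\cdot y}$ with $|\xi|\le\gamma$.

The coefficients satisfy $\phi_\xi''=|\xi|^2\phi_\xi$, so they extend to $\mathbb R$. Splitting them into even and odd parts gives, for all $x_1$,
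$$|\phi_\xi(x_1)|\le Ce^{|\xi|(|x_1|-j)}\|\phi\|_j\quad(\xi\ne0),\qquad|\phi_0(x_1)|\le\max(1,|x_1|/j)\|\phi\|_j.$$
Let $\gamma_+$ be the least frequency length greater than $\gamma$. Let $\gamma_-$ be the maximum of $\gamma/2$ and the frequency lengths not exceeding $\gamma$.

In both cases $\gamma_-\le\gamma<\gamma_+$, and (6.3) holds with
$$a_{ij}=Ce^{\gamma_-(i-j)}\quad(i>j),\qquad a_{ij}=Ce^{\gamma_+(i-j)}\quad(i\le j).$$
For $i\neq j$ this follows by summing the modes, and for $i=j$ by the triangle inequality. Also $b_j\le Cj^4e^{\gamma j}$, so $W_i\le Ci^5e^{\gamma i}\le CM_i$. Thus Proposition 6 applies.

For an entire solution with $\|w\|_j\le CM_j$ we have the sharper bound
$$D_j+\|\min(u,v)\|_j\le C\varepsilon e^{\gamma j}.$$
In the polynomial case this is (6.1), since $\tau_j=1$. In the periodic case, Theorem 4 and (2.5) on unit balls give
$$\min(u,v)+|w-\tilde w|+|\Delta\tilde w|\le C\varepsilon\cosh(\gamma x_1).$$
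The bound then follows by comparing $\tilde w-P_j\tilde w$ with $\pm C\varepsilon(\cosh\gamma j-\cosh\gamma x_1)$.

Now (6.6) yields
$$\mathcal E(r_i)\le C\varepsilon e^{\gamma i}\ \text{ if }\gamma_-<\gamma,\qquad\mathcal E(r_i)\le C\varepsilon\,i\,e^{\gamma i}\ \text{ if }\gamma_-=\gamma. \tag{7.2}$$
With $\varepsilon=1$, this proves existence and the upper bounds, including the converse in Theorem 3.

The map in Theorem 2 is $(u,v)\mapsto\Lambda w$. For $(u,v)\in\mathcal S_d$, (7.2) shows that $\Lambda w$ is a polynomial of degree at most $d$. If its degree were smaller, we would have
$$u+v=O\big(|x|^{d-1}+|x|^{(d-1)/2}\log|x|\big).$$
This contradicts the definition of $\mathcal S_d$ if $d\ge2$, and (F3) if $d=1$. Conversely, if $h$ has degree $d$, the solution from Proposition 6(ii) lies in $\mathcal S_d$ by (7.2).

### Lower bounds

**Lemma 7.** Let $\varepsilon_k\to0$, and let solutions $(u_k,v_k)$ of $(S_{\varepsilon_k})$ converge uniformly near $x_0$ to $(\phi^+,\phi^-)$, where $\phi$ is harmonic and $\zeta=\nabla\phi(x_0)\ne0$. Suppose $x_k\to x_0$ and $w_k(x_k)=0$. Then, along a subsequence, $u_k(x_k)/\varepsilon_k$ has a positive limit and $\nabla w_k(x_k)$ tends to a positive multiple of $\zeta$.

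*Proof.* By Theorem 4 and (2.2), there are harmonic functions $\phi_k\to\phi$ with $|u_k-\phi_k^+|+|v_k-\phi_k^-|\le C\varepsilon_k$ near $x_0$. In particular $|\phi_k(x_k)|\le C\varepsilon_k$.

So a subsequence of $\varepsilon_k^{-1}(u_k,v_k)(x_k+\varepsilon_kx)$ converges in $C^1_{\rm loc}$ to an entire solution of $(S_1)$ at bounded distance from $((\zeta\cdot x)^+,(\zeta\cdot x)^-)$. Both its components are nontrivial, hence positive. By (F3) it is a one-dimensional profile in the direction $\zeta$. ∎

In Theorem 2, $r^{-d}(u,v)(rx)$ solves $(S_\varepsilon)$ with $\varepsilon=r^{-(d+1)/2}$. It converges to $(h_d^+,h_d^-)$, where $h_d$ is the leading part of $h$. Since $h_d$ changes sign, Hopf's lemma gives a zero $x_0$ with $\nabla h_d(x_0)\ne0$. By homogeneity we may take $x_0\in B_{1/2}$.

The rescaled functions $w$ have zeros tending to $x_0$. Lemma 7, applied to arbitrary sequences $r\to\infty$, and (2.2) give
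$$\mathcal E(r)\ge c\,r^d\varepsilon=c\,r^{(d-1)/2}.$$

In Theorem 3, $e^{-\alpha r}(u,v)(\pm(r+x_1),y)$ solves $(S_\varepsilon)$ with $\varepsilon=e^{-\alpha r/2}$. For a suitable sign, it converges to the positive and negative parts of $e^{\alpha x_1}\vartheta(y)$, where $\vartheta\not\equiv0$ has mean zero. The same argument at a regular zero with $x_1=-1$ gives $\mathcal E(r)\ge ce^{\alpha r/2}$.

This completes the proofs of Theorems 2 and 3. ∎

### Proof of the Corollary

Let $h=\operatorname{Re}z^d-1$. Its zero set $Z$ consists of $d$ disjoint smooth unbounded curves and has a tubular neighbourhood of fixed width. Since $|\nabla h|=d|z|^{d-1}$ and $h(0)\ne0$,
$$|h(x)|\ge c(1+|x|)^{d-1}\min\big(1,\operatorname{dist}(x,Z)\big).$$
Proposition 6 and (7.2) give positive solutions of $(S_\varepsilon)$ with
$$|u-h^+|+|v-h^-|\le C\varepsilon(1+|x|)^{d-1}.$$
So for small $\varepsilon$, all zeros of $w$ lie within distance $C\varepsilon$ of $Z$, and $w$ changes sign on each normal segment of the tube.

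Orient these segments by $\nabla h$. For small $\varepsilon$, the derivative of $w$ along them is positive at every zero of $w$. Otherwise, take $\varepsilon_k\to0$ and zeros $x_k$ where this fails. If a subsequence of $x_k$ converges, Lemma 7 with $\phi=h$ gives a contradiction. If $|x_k|\to\infty$, apply Lemma 7 to $|x_k|^{-d}(u_k,v_k)(|x_k|\,\cdot)$, with $\phi=\operatorname{Re}z^d$.

Thus each segment contains exactly one zero, and $\{w=0\}$ is a smooth normal graph over $Z$. The pair $\varepsilon^{-2}(u,v)$ is the required solution of $(S_1)$. ∎

## 8. Arbitrary growth: proof of Theorem 1

In part (a) let $\mathbf U=(h,0)$, and in part (b) let $\mathbf U=(u,v)$. In both cases $\mathbf U=(U_1,U_2)$ satisfies the equations $(S_1)$. Put $M(r)=\max_{\overline B_r}|\mathbf U|$. By Theorem 2, we may assume that $M$ is not polynomially bounded.

**Step 1: a convex measure of growth.** Define
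$$H=r^{1-N}\int_{\partial B_r}|\mathbf U|^2,\qquad I=r^{2-N}\int_{B_r}U_1^2U_2^2,\qquad E=I+r^{2-N}\int_{B_r}|\nabla\mathbf U|^2,$$
and regard them as functions of $t=\log r$. The divergence theorem and the Pohozaev identity (see [W1, §2]), followed by Cauchy–Schwarz, give
$$\dot H=2(E+I),\qquad\dot E=2r^{3-N}\int_{\partial B_r}|\partial_r\mathbf U|^2+2I\ge\frac{2(E+I)^2}{H}+2I.$$
So Almgren's quotient $n=E/H>0$ satisfies $\dot n\ge2(1+n)I/H$. Therefore $m(t)=\int_0^tn$ is convex and increasing, and for $t\ge0$
$$e^{2m(t)}\le H(t)/H(0)\le(1+n(t))\,e^{2m(t)}.$$

Since $|\mathbf U|^2$ is subharmonic, $M(e^t)^2\le C\tau^{1-N}H(t+\tau/2)$ for $0<\tau\le1$. In particular $n(t)\to\infty$, because otherwise $M$ would be polynomially bounded. Using $n(t+\tau/2)\le2m(t+\tau)/\tau$, we obtain
$$c\,e^{m(t)}\le M(e^t)\le C\tau^{-N/2}\big(1+m(t+\tau)\big)^{1/2}e^{m(t+\tau)}\qquad(t\ge0). \tag{8.1}$$

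**Step 2: the radii.** Let $T$ be the inverse function of $m$. It is concave, and $T'\to0$. Set
$$t_j=T(j)-j^{-2},\qquad r_j=e^{t_j},\qquad M_j=j^{N+1}e^j,\qquad\nu_j=\frac1{t_{j+1}-t_j}.$$
By (8.1) with $\tau=j^{-2}$, we have $M(r_j)=O(M_j)$.

The sequence $\nu_j$ increases to infinity. Since $t_{j+1}-t_j\ge j^{-2}-(j+1)^{-2}$, we have $\nu_j\le2j^3$ and $\tau_j\ge1/(2j^3)$. Also $t_j\le Cj$. Hence
$$b_j\le Cj^{N+11}e^{j/2}. \tag{8.2}$$

**Step 3: the truncations.** Let $A=8N+20$, and set
$$\gamma_j=\tfrac12\nu_j+A\nu_j^{2/3},\qquad L_j\phi=\sum_{\ell\le\gamma_j}\phi_\ell.$$
Then (6.3) holds with
$$a_{ij}=C(1+\gamma_j)^{N-1}e^{\gamma_j(t_i-t_j)}.$$
Indeed, for $i\ge j$ we bound $\|L_j\phi\|_i$ by summing (7.1) over $\ell\le\gamma_j$. If $0\le t_j-t_i\le1/(1+\gamma_j)$, we use $\|\phi-L_j\phi\|_i\le\|\phi\|_j+\|L_j\phi\|_j$. If $t_j-t_i$ is larger, we sum (7.1) over $\ell>\gamma_j$.

Define $s_1=0$ and
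$$s_{j+1}-s_j=\gamma_j(t_{j+1}-t_j)=\tfrac12+A\nu_j^{-1/3}.$$
Since $\gamma_j$ is increasing, $\gamma_j(t_i-t_j)\le s_i-s_j$ for all $i,j$. Since $\nu_j\le2j^3$ and $\nu_j\to\infty$,
$$s_j\ge\frac{j-1}2+\frac A2\log j,\qquad s_j=\Big(\frac12+o(1)\Big)j.$$
Combining these facts with (8.2),
$$W_i\le Ce^{s_i}\Big(1+\sum_jj^{\,3(N-1)+N+11-A/2}\Big)\le Ce^{s_i}=e^{(1/2+o(1))i}.$$
In particular (6.4) holds.

Proposition 6 now provides a positive solution in case (a), and a harmonic function $h$ in case (b). In both cases
$$\mathcal E(r_i)\le e^{(1/2+o(1))i}.$$

**Step 4: conclusion.** The set $\bigcup_j[t_j,T(j)]$ has finite length. Let $t=\log r$ be large and outside this set, and choose $i$ with $t_{i-1}<t\le t_i$. Then $t>T(i-1)$, so (8.1) gives
$$i-1<m(t)\le\log M(r)+C.$$
Therefore
$$\mathcal E(r)\le\mathcal E(r_i)\le M(r)^{1/2+o(1)}.$$
In case (a), $M=M_h$ and the proof is complete. In case (b), the inequality $M\le M_h+\mathcal E$ gives $M(r)\le2M_h(r)$ for all large such $r$. So $h$ is nonconstant and $(u,v)$ is modelled on $h$. ∎

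## References

[BLWZ] H. Berestycki, T.-C. Lin, J. Wei, C. Zhao, *On phase-separation models: asymptotics and qualitative properties*, Arch. Ration. Mech. Anal. 208 (2013).

[BTWW] H. Berestycki, S. Terracini, K. Wang, J. Wei, *On entire solutions of an elliptic system modeling phase separations*, Adv. Math. 243 (2013); arXiv:1204.1038.

[DWZ] E. N. Dancer, K. Wang, Z. Zhang, *The limit equation for the Gross–Pitaevskii equations and S. Terracini's conjecture*, J. Funct. Anal. 262 (2012).

[KPV] M. Kowalczyk, A. Pistoia, G. Vaira, *Phase separating solutions for two component systems in general planar domains*, arXiv:2201.07860.

[NTTV] B. Noris, H. Tavares, S. Terracini, G. Verzini, *Uniform Hölder bounds for nonlinear Schrödinger systems with strong competition*, Comm. Pure Appl. Math. 63 (2010).

[SZ1] N. Soave, A. Zilio, *Entire solutions with exponential growth for an elliptic system modeling phase-separation*, arXiv:1303.3797.

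[SZ2] N. Soave, A. Zilio, *Multidimensional entire solutions for an elliptic system modelling phase separation*, Anal. PDE 9 (2016).

[SZ3] N. Soave, A. Zilio, *On phase separation in systems of coupled elliptic equations: asymptotic analysis and geometric aspects*, arXiv:1506.07779.

[TT] H. Tavares, S. Terracini, *Regularity of the nodal set of segregated critical configurations under a weak reflection law*, Calc. Var. Partial Differential Equations 45 (2012).

[W1] K. Wang, *On the De Giorgi type conjecture for an elliptic system modeling phase separation*, Comm. Partial Differential Equations 39 (2014); arXiv:1207.5285.

[W2] K. Wang, *Harmonic approximation and improvement of flatness in a singular perturbation problem*, Manuscripta Math. 146 (2015); arXiv:1401.3517.
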